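\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{proposition}{Proposition}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator*{\argmin}{argmin}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\cov}{cov}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Uniform Inference in Dynamic Panel Data Models with Interactive Effects of Arbitrary Strength}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We construct honest confidence intervals for the slopes in an $N\times T$ panel with at most $R$ interactive fixed effects and predetermined regressors, such as lagged outcomes. Neither the strength of the factors nor the form of the feedback is restricted. This case was left open by Armstrong, Weidner and Zeleneev. Our estimator debiases a nuclear norm estimator, is computed by convex programming, and has error of order $R\sqrt{\log(e+N/T)/(NT)}+e^{-cT/R}$. Next, we show that no procedure can do better, apart from constant factors and the value of $c$. For bounded $R$, the rate $(NT)^{-1/2}$ is therefore uniformly attainable if and only if $N/T$ is bounded. This equivalence persists when the errors are independent standard gaussian.
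\end{abstract}

\section{Introduction}

Interactive fixed effects are a standard way of controlling for common shocks that affect individuals, firms or countries differently. In many applications the regressors also respond to past outcomes. We study inference on $\beta$ in the model
\begin{equation}\label{dgp}
y_{i,t}=x_{i,t}'\beta+\lambda_i'f_t+\eps_{i,t},\qquad i=1,\dots,N,\quad t=1,\dots,T,
\end{equation}
where the loadings $\lambda_i$ and the factors $f_t$ are unobserved $R\times1$ vectors. The $K\times1$ vector $x_{i,t}$ is only required to be predetermined. It may contain lags of $y_{i,t}$, and it may depend on the loadings, the factors and all past errors.

The large panel theory begun by Pesaran (2006) and Bai (2009) assumes that the factors are strong enough to be recovered. Under this assumption, and with $N$ and $T$ of the same order, Moon and Weidner (2017) obtained $\sqrt{NT}$-inference with predetermined regressors. Without strong factors, the best uniform rate that we know of for general predetermined regressors is $\min(N,T)^{-1/2}$. It is attained by least squares and by nuclear norm methods (Moon and Weidner, 2015, 2018).

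Better results are available under further restrictions. Zhu (2019) obtained the rate $(NT)^{-1/2}$ with independent gaussian errors and an exogenous regressor that follows a factor model. Chetverikov and Manresa (2022) also use a factor model for the regressors. Higgins (2021) handles a lagged outcome by using strictly exogenous covariates as instruments, and assumes strong factors for inference. The closest work is Armstrong, Weidner and Zeleneev (2023). They show that weak factors can destroy the coverage of the usual intervals, and they construct honest, bias-aware intervals of length of order $1/\min(N,T)$. Their weights depend on the entire path of the regressors, which are taken to be strictly exogenous. Their footnote 7 leaves lagged outcomes as an open problem.

Our approach follows that of Kock and Tang (2015) for dynamic panels with additive, weakly sparse effects, which builds on Zhang and Zhang (2014) and van de Geer et al.\ (2014). They estimate the incidental parameters by regularization and undo the resulting bias with an approximate inverse built from nodewise regressions. The estimation error then splits into a martingale and a remainder that is controlled by oracle inequalities. We carry this scheme over from sparse vectors to matrices of low rank. Feedback forces the correction to respect the order of time. We therefore regress each period only on earlier periods to form instruments, and combine each residual only with later residuals to remove what is left of the factors.

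Our main result is that the minimax length of a confidence interval is of order
\begin{equation}\label{headline}
R\sqrt{\frac{\log(e+N/T)}{NT}}
\end{equation}
whenever $N$ and $T$ exceed constant multiples of $R$ and $R\log(e+N/T)$, respectively. In shorter panels a term that is exponentially small in $T/R$ has to be added, because $\beta$ is not point identified. For bounded $R$ and $N\asymp T$, (\ref{headline}) is the square of the rate $\min(N,T)^{-1/2}$. When $N/T$ tends to zero or infinity, it is also of smaller order than $1/\min(N,T)$. The logarithm comes from a lower bound in which the regressor gradually reveals the loadings while the factor dies out. We also show that a power of this logarithm remains necessary with one factor and independent gaussian errors.

Several ingredients have earlier sources. Predictable debiasing weights were used by Deshpande et al.\ (2018) and Deshpande, Javanmard and Mehrabi (2023). Ours are the weights of the ridge forecaster of Vovk (2001) and Azoury and Warmuth (2001). Choosing a debiasing matrix by convex programming is due to Javanmard and Montanari (2014). Removing effects by combining periods goes back to Holtz-Eakin, Newey and Rosen (1988) and Arellano and Bover (1995). Higgins (2021) reduces the cross-sectional dimension by projecting on the regressors.

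Section \ref{model} gives the assumptions and the oracle inequalities. Section \ref{inference} constructs the debiased estimator and bounds its error. Section \ref{honest} treats confidence intervals and their optimality, and Section \ref{conclusion} concludes. Appendix A contains the proofs and Appendix B the auxiliary results.

\section{The Model}\label{model}

\subsection{Notation}

For a matrix $A$, we write $\|A\|$, $\|A\|_F$ and $\|A\|_*$ for the spectral, Frobenius and nuclear norms, and $\langle A,B\rangle=\tr(A'B)$. The singular value decomposition of $A$ truncated after $R$ terms is $[A]_R$. The symbol $\preceq$ is the positive semidefinite order. For a $T\times T$ matrix $A$, let $A_{\le t,\ge t}$ be the block with rows $1,\dots,t$ and columns $t,\dots,T$, and put
\[
\|A\|_H=\max_{1\le t\le T}\|A_{\le t,\ge t}\|.
\]
This is the Hankel seminorm of Arveson (1975). It is at most $\|A\|$ and vanishes on strictly lower triangular matrices.

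The $\psi_j$-norm of a random variable is its Orlicz norm for $\psi_j(x)=e^{x^j}-1$. Thus the $\psi_1$-norm of a square is the squared $\psi_2$-norm. We set
\[
n=N\wedge T,\qquad \bar n=N\vee T,\qquad m=1+\log(\bar n/T),
\]
so that $m\asymp\log(e+N/T)$. Unless stated otherwise, $C$ is a constant that depends only on $K$ and on the number $\kappa$ introduced below. It may change from line to line. All minimizers are chosen measurably.

Let $X_k$ be the $N\times T$ matrix of the $k$th regressor and $X(b)=\sum_{k=1}^Kb_kX_k$. Then (\ref{dgp}) reads
\[
Y=X(\beta)+\Gamma+\eps,\qquad \Gamma_{i,t}=\lambda_i'f_t.
\]
The $t$th columns of $Y$ and $\eps$ are $y_t$ and $\eps_t$, and $x_t$ is the $N\times K$ matrix with rows $x_{i,t}'$.

\subsection{The Objective Function and Assumptions}

We start from the nuclear norm estimator of Moon and Weidner (2018),
\[
\hat\beta\in\argmin_{b\in\mathbb R^K}\|Y-X(b)\|_*.
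\]
At a trial value $b$, the effects are estimated by $[Y-X(b)]_R$. This leaves the residuals
\[
\hat\eps(b)=Y-X(b)-[Y-X(b)]_R.
\]

\begin{assumption}\label{a1}
There are a filtration $(\mathcal F_t)_{t=0}^T$ and a constant $\sigma>0$ such that $x_t$ is $\mathcal F_{t-1}$-measurable, $\eps_t$ is $\mathcal F_t$-measurable, and
\[
\E[\exp(a'\eps_t)\mid\mathcal F_{t-1}]\le\exp(\sigma^2\|a\|^2/2)\qquad\text{for all }a\in\mathbb R^N,\ t=1,\dots,T.
\]
\end{assumption}

The inequality holds if, given the past, the $\eps_{i,t}$ are centered, independent across $i$ and uniformly subgaussian. It also permits bounded conditional heteroskedasticity and weak cross-sectional dependence. For example, $\eps_t$ may be conditionally centered gaussian with a covariance matrix of norm at most $\sigma^2$.

\begin{assumption}\label{a2}
$\rank(\Gamma)\le R$ for a known integer $R\ge1$.
\end{assumption}

The singular values of $\Gamma$ are not bounded from above or below, and $R$ may overstate the number of factors. The matrix $\Gamma$ may be deterministic or random.

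A regressor of low rank cannot be separated from $\Gamma$. For a fixed $\kappa\ge1$ we therefore consider the event
\[
\mathcal D=\Big\{\sum_{k=1}^K\|X_k\|_F^2\le\kappa NT\quad\text{and}\quad\|X(v)\|_*\ge\kappa^{-1}n\sqrt{\bar n}\,\|v\|\ \text{ for all }v\in\mathbb R^K\Big\}.
\]
A matrix of independent standard gaussian entries has nuclear norm of order $n\sqrt{\bar n}$. So $\mathcal D$ says that the regressors have bounded second moments and some idiosyncratic variation. They need not follow a factor model. The event is determined by the observed regressors, and Lemma \ref{ar} in Appendix A verifies it for stable panel autoregressions. On $\mathcal D$ we have $\|X(v)\|_F\le\sqrt{\kappa NT}\|v\|$.

\subsection{The Oracle Inequalities}

\begin{lemma}[Oracle inequalities]\label{oracle}
\leavevmode
\begin{enumerate}[(a)]
\item Let Assumption \ref{a2} hold and $n\ge32\kappa^3R$. On $\mathcal D$, $\|\hat\beta-\beta\|\le4\kappa\|\eps\|/\sqrt{\bar n}$.
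\item Let $G=L+E+V$ with $\rank(L)\le R$. Then $D=L-[G]_R$ has rank at most $2R$ and
\[
\|D\|_F\le2\sqrt{2R}\,\|E\|+2\|V\|_F.
\]
\end{enumerate}
\end{lemma}

Both bounds are of a standard type. Part (a) only says that $\hat\beta$ has bounded error, which is all we shall need. Part (b) gives, for every $b$,
\begin{equation}\label{resid}
\hat\eps(b)=\eps+X(\beta-b)+D,\qquad\|D\|_F\le2\sqrt{2R}\,\|\eps\|+2\|X(\beta-b)\|_F,
\end{equation}
with $\rank(D)\le2R$. Factors that are too weak to be detected end up in $D$.

\section{Inference}\label{inference}

\subsection{The Debiased Estimator $\tilde\beta$}

We shall construct $N\times K$ instruments $z_t$, the matrix $J=\sum_tz_t'x_t$ with inverse $\hat\Theta$, and a vector of corrected scores $S(b)\in\mathbb R^K$. Define the remainder $\Delta(b)$ by
\[
S(b)=J(\beta-b)+\sum_{t=1}^Tz_t'\eps_t+\Delta(b).
\]
One debiasing step then gives
\begin{equation}\label{step}
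b+\hat\Theta S(b)=\beta+\hat\Theta\sum_{t=1}^Tz_t'\eps_t+\hat\Theta\Delta(b).
\end{equation}
The remainder depends on the error in $b$, so we repeat the step:
\[
b^{(0)}=\hat\beta,\qquad b^{(j+1)}=b^{(j)}+\hat\Theta S(b^{(j)}),\qquad\tilde\beta=b^{(\lceil\log_2(NT)\rceil)}.
\]
If $J$ is singular we put $\tilde\beta=\hat\beta$.

\subsection{Construction of $\hat\Theta$}

The instruments must be predictable, so that the sum in (\ref{step}) is a martingale. They must also be small in spectral norm, so that they are nearly orthogonal to every matrix of low rank. Define
\[
\Psi_t=\bar nI_N+\sum_{s=1}^tx_sx_s',\qquad z_t=\sqrt{\bar n}\,\Psi_t^{-1}x_t.
\]
Up to a $K\times K$ normalization, $z_t$ is the residual from a ridge regression of $x_t$ on $x_1,\dots,x_{t-1}$. These are nodewise regressions in which the nodes are the periods. Let $Z_k$ be the $N\times T$ matrix whose $t$th column $z_{k,t}$ is the $k$th column of $z_t$. Then $J_{kl}=\langle Z_k,X_l\rangle$.

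\begin{lemma}\label{instr}
For all values of the regressors, $\|Z_k\|\le1$ for each $k$ and $J$ is symmetric. On $\mathcal D$, $J\succeq n\sqrt{\bar n}\,I_K/(2\kappa^3)$.
\end{lemma}

The obvious score is $\langle Z_k,\hat\eps(b)\rangle$. By (\ref{resid}) and H\"older's inequality, its remainder at $b=\beta$ is at most $4R\|\eps\|$, which corresponds to the rate $R/n$. This is sufficient when $N\asymp T$. For other shapes we need a further correction.

\subsection{Construction and Properties of the Corrected Scores}

If $N\le T$, we extract the factors after multiplying by the instruments:
\[
S_k(b)=\tr(G-[G]_R),\qquad G=(Y-X(b))Z_k'.
\]
The noise in the $N\times N$ matrix $G$ is the martingale $\sum_t\eps_tz_{k,t}'$. Its norm is of order $\sigma\sqrt N$ however large $T$ is.

If $N>T$, the natural counterpart is the $T\times T$ matrix $Z_k'\hat\eps(b)$. Its noise has entries $z_{k,s}'\eps_t$, which are valid moments only for $s\le t$. Below the diagonal, feedback can make them of order $\sigma\sqrt N$. We must therefore remove a matrix of low rank while seeing accurately only an upper triangle. Put
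\begin{equation}\label{tuning}
c_0=\frac1{2\cdot10^6K\kappa^7},\qquad\theta=m\wedge\frac{c_0n}R,\qquad q=8R\theta,
\end{equation}
and let $W=\diag(e^{\theta/T},e^{2\theta/T},\dots,e^{\theta})$. With $M=WZ_k'\hat\eps(b)W^{-1}$, define
\begin{equation}\label{program}
\hat Q\in\argmin\big\{\|MQ\|_H:\ Q\text{ lower triangular},\ \|Q\|\le1,\ \tr(I-Q)\le q\big\}
\end{equation}
and $S_k(b)=\tr(M\hat Q)$.

Problem (\ref{program}) is a semidefinite program. Since $\hat Q$ is lower triangular, it combines each residual only with later ones. The constraints keep it close to the identity, and the objective makes it suppress the factors. Conjugation by $W$ preserves ranks and traces. It damps the entries far above the diagonal, which is what reduces a loss of $m$ to a loss of $\sqrt m$.

\begin{lemma}\label{filter}
Let $M=L+E+V+B$ be $T\times T$ matrices such that $\rank(L)\le r$, $E+V$ is upper triangular and $B$ is strictly lower triangular. Let $\hat Q$ solve (\ref{program}) for some $q\ge r\ge1$. Then
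\[
|\tr(M\hat Q)-\tr(E+V)|\le20q\tau,\qquad\tau=\|E\|+\frac{2\|V\|_F}{\sqrt q}+2e^{-q/(2r)}\frac{\|L\|_F}{\sqrt r}.
\]
\end{lemma}

Lemma \ref{filter} is deterministic. The matrix $B$, which carries the feedback, does not enter the bound. The size of $L$ is discounted exponentially in $q/r$.

\subsection{The Rate of Convergence of $\tilde\beta$}

Define
\[
a_{N,T}=R\sqrt{\frac m{NT}}+e^{-c_0T/R}.
\]

\begin{thm}\label{upper}
Let Assumptions \ref{a1} and \ref{a2} hold and let $n\ge R/c_0$. There is a constant $C_1$, depending only on $K$ and $\kappa$, such that for all $x>0$
\[
\Prob\big(\{\|\tilde\beta-\beta\|>C_1\sigma a_{N,T}\,x\}\cap\mathcal D\big)\le2e^{-x^2}.
\]
\end{thm}

The bound holds in finite samples, and the estimator does not use $\sigma$. If $u=c_0T/R\ge m$, then $e^{-u}\le e^{-m/2}/u\le R/(c_0\sqrt{NT})$. Hence $a_{N,T}$ is of the order (\ref{headline}) as soon as $T\ge Rm/c_0$. In particular, for bounded $R$ and $N/T$, the coefficients of a stable panel autoregression are estimated at the rate $(NT)^{-1/2}$ whether the factors are strong, weak or absent.

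\section{Honest Confidence Intervals}\label{honest}

Fix $\alpha\in(0,1/3)$. A model consists of a value of $\beta$ and a joint law of the regressors, $\Gamma$ and $\eps$. Let $\mathcal P$ be the set of models satisfying Assumptions \ref{a1} and \ref{a2} for given $N$, $T$, $R$ and $\sigma$. Let $\mathcal P_\kappa$ consist of those with $\Prob(\mathcal D)\ge1-\alpha/2$. Put
\[
I_k=\big[\tilde\beta_k-h,\ \tilde\beta_k+h\big],\qquad h=C_1\sigma a_{N,T}\sqrt{\log(4/\alpha)}.
\]

\begin{thm}\label{ci}
Let $n\ge R/c_0$. Then $\inf_{\mathcal P_\kappa}\Prob(\beta_k\in I_k\text{ for all }k)\ge1-\alpha$. If $I_k$ is replaced by $\mathbb R$ when $\mathcal D$ fails, the same holds with the infimum taken over $\mathcal P$.
\end{thm}

As in Armstrong, Weidner and Zeleneev (2023), the intervals allow for the remaining bias. They require an upper bound on $\sigma$. By (\ref{resid}), Theorem \ref{upper} and Lemma \ref{noise} below, $\|\hat\eps(\tilde\beta)-\eps\|_F=o_p(\sigma\sqrt{NT})$ on $\mathcal D$ when $R/n\to0$. The residuals therefore supply such a bound whenever $\sigma$ is at most a known multiple of the root mean square of the errors.

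The next theorem shows that the intervals cannot be shortened, even with a single regressor.

\begin{thm}\label{lower}
Let $K=1$, $\kappa\ge7$, $1\le R\le n$ and $N\ge N_0$, where $N_0$ depends only on $\alpha$. Let $I$ be any interval computed from the data.
\begin{enumerate}[(a)]
\item Suppose $\inf_{\mathcal P_\kappa}\Prob(\beta\in I)\ge1-\alpha$. Then there is a model in $\mathcal P_\kappa$ with $\Gamma=0$ in which, with probability at least $1-3\alpha$,
\[
\diam(I)\ge\frac\sigma{120}\Big(R\sqrt{\frac m{NT}}\ \vee\ e^{-10T/R}\Big).
\]
\item Let $N\ge T$. Suppose only that $\Prob(\beta\in I)\ge1-\alpha$ in those models of $\mathcal P_\kappa$ in which $\rank(\Gamma)\le1$ and the $\eps_{i,t}$ are i.i.d.\ $N(0,\sigma^2)$ and independent of $\Gamma$. Then in one such model with $\Gamma=0$, with probability at least $1-3\alpha$,
\[
\diam(I)\ge c\,\sigma m^{1/4}/\sqrt{NT},
\]
where $c>0$ depends only on $\alpha$.
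\end{enumerate}
\end{thm}

Let $\mathcal L_{N,T}$ be the infimum of all $l$ for which some estimator $b$ satisfies $\inf_{\mathcal P_\kappa}\Prob(|b-\beta|\le l)\ge1-\alpha$. Theorems \ref{ci} and \ref{lower}(a) together give the minimax rate.

\begin{corollary}\label{minimax}
Let $K=1$, $\kappa\ge7$, $n\ge R/c_0$ and $N\ge N_0$. Then
\[
\frac1{480}\Big(R\sqrt{\frac m{NT}}+e^{-10T/R}\Big)\le\frac{\mathcal L_{N,T}}\sigma\le C_1\sqrt{\log(4/\alpha)}\Big(R\sqrt{\frac m{NT}}+e^{-c_0T/R}\Big).
\]
If in addition $T\ge Rm/c_0$, then $\mathcal L_{N,T}\asymp\sigma R\sqrt{m/(NT)}$.
\end{corollary}

For bounded $R$ there are three regimes. If $N/T$ is bounded, the parametric rate is attainable. If $N/T\to\infty$, it is not, and the loss is exactly $\sqrt{\log(N/T)}$ as long as $\log(N/T)$ is below a small multiple of $T$. By part (b), the failure of the parametric rate does not depend on cross-sectional dependence or on an unknown error distribution.

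Finally, if $T$ is fixed, no estimator is uniformly consistent. The proof exhibits two gaussian models with different slopes that generate the same data. Chamberlain (2022) found identification failures under feedback in models with heterogeneous coefficients. Our example does not conflict with the $\sqrt N$-consistency of quasi-differencing estimators, which is a pointwise result under rank conditions.

All the lower bounds are attained at $\Gamma=0$. An honest interval must thus pay for the possibility of weak factors even when there are none. Zhu (2019) made a related observation for exogenous regressors.

\section{Conclusion}\label{conclusion}

We have shown how to conduct honest inference with interactive effects of arbitrary strength when the regressors are merely predetermined, and we have determined the optimal rate. Two gaps remain. The constants in the exponents of Corollary \ref{minimax} differ. In the submodel with i.i.d.\ gaussian errors, we only locate the logarithmic loss between $m^{1/4}$ and $m^{1/2}$.

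Our results concern rates. The numerical constants are far too conservative for applied work, and we have not studied the procedure by simulation. Calibrating the intervals and allowing $K$ to be large are natural next steps.

\section{Appendix A}

\subsection{Sufficient Conditions for $\mathcal D$}

\begin{lemma}\label{ar}
Let $x_{i,t}=(y_{i,t-1},\dots,y_{i,t-K})'$. Let Assumption \ref{a1} hold, with $\Gamma$ and the initial values $\mathcal F_0$-measurable. Suppose that for a constant $A$:
\begin{enumerate}[(i)]
\item $\sigma\le A$, and the power series coefficients of $1/(1-\sum_l\beta_lz^l)$ have absolute sum at most $A$;
\item $\|\Gamma\|_F^2+\sum_{l=0}^{K-1}\|y_{-l}\|^2\le ANT$;
\item $\sum_{t\le T-K}\|\eps_t\|^2\ge NT/A$ with probability tending to one.
\end{enumerate}
Then $\Prob(\mathcal D)\to1$ as $N,T\to\infty$, for some $\kappa$ depending only on $A$ and $K$.
\end{lemma}

\begin{proof}
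In this proof constants depend on $A$ and $K$. By (i), the lag polynomial has no roots in the unit disc, so $\|\beta\|\le C$. Solving the recursion gives $\|Y\|_F+\sum_k\|X_k\|_F\le C(\sqrt{NT}+\|\eps\|_F)$. By Proposition \ref{conc}, $\|\eps\|\le C\sqrt{\bar n}$ with probability tending to one. Since $\|\eps\|_F\le\sqrt n\|\eps\|$, this gives the first condition in $\mathcal D$.

Let $V_k$ have columns $\eps_{t-k}$, with zeros for $t\le k$, and put
\[
G_{kl}=\frac{\langle V_k,X_l\rangle}{NT}=\frac1{NT}\sum_{s=1}^{T-k}\eps_s'y_{s+k-l}.
\]
For predictable $a_s$ we have $\E(\sum_s\eps_s'a_s)^2\le\sigma^2\E\sum_s\|a_s\|^2$, and also $\E\|\eps\|_F^2\le\sigma^2NT$. Taking $a_s=y_{s+k-l}$ gives $G_{kl}=o_p(1)$ for $l>k$. Taking $a_s=y_s-\eps_s$ gives $G_{kk}\ge1/A-o_p(1)$. By the Cauchy--Schwarz inequality, all entries are bounded by $C$ with probability tending to one. So, with probability tending to one, the smallest singular value of $G$ is at least $1/C$. Since $\|V_k\|\le\|\eps\|$, it follows that
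\[
\|X(v)\|_*\ge\max_k|\langle V_k,X(v)\rangle|/\|\eps\|\ge NT\|v\|/(C\sqrt{\bar n})=n\sqrt{\bar n}\,\|v\|/C.\qedhere
\]
\end{proof}

\subsection{Proofs of Lemmas \ref{oracle} and \ref{instr}}

\begin{proof}[Proof of Lemma \ref{oracle}]
(a) Let $d=\beta-\hat\beta$, and let $P_1$ and $P_2$ project on the column and row spaces of $\Gamma$. Put $A^\perp=(I-P_1)X(d)(I-P_2)$ and $A=X(d)-A^\perp$. Then $\rank(A)\le2R$, $\|A\|_F\le\|X(d)\|_F$ and $\|\Gamma+A^\perp\|_*=\|\Gamma\|_*+\|A^\perp\|_*$. By the definition of $\hat\beta$,
\[
\|\Gamma\|_*+\|\eps\|_*\ge\|\Gamma+X(d)+\eps\|_*\ge\|\Gamma\|_*+\|X(d)\|_*-2\|A\|_*-\|\eps\|_*.
\]
On $\mathcal D$ we have $2\|A\|_*\le2\sqrt{2R\kappa NT}\|d\|\le n\sqrt{\bar n}\|d\|/(2\kappa)$. Hence $n\sqrt{\bar n}\|d\|/(2\kappa)\le2\|\eps\|_*\le2n\|\eps\|$.

(b) Since $[G]_R$ is a best approximation of rank $R$, $\|D+E+V\|_F^2\le\|E+V\|_F^2$. Therefore
\[
\|D\|_F^2\le2|\langle D,E+V\rangle|\le2\|D\|_F\big(\sqrt{2R}\|E\|+\|V\|_F\big).\qedhere
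\]
\end{proof}

\begin{proof}[Proof of Lemma \ref{instr}]
We have $\Psi_t(\Psi_{t-1}^{-1}-\Psi_t^{-1})\Psi_t=x_tx_t'+x_tx_t'\Psi_{t-1}^{-1}x_tx_t'\succeq x_tx_t'$. Thus
\[
\sum_kZ_kZ_k'=\sum_tz_tz_t'\preceq\bar n\sum_t(\Psi_{t-1}^{-1}-\Psi_t^{-1})\preceq I_N.
\]
Next, $J=\sqrt{\bar n}\sum_tx_t'\Psi_t^{-1}x_t$ is symmetric. As $\Psi_t\preceq\Psi_T$, we get $v'Jv\ge\sqrt{\bar n}\tr(X(v)'\Psi_T^{-1}X(v))$. Choose $O$ with $\|O\|\le1$ and $\langle O,X(v)\rangle=\|X(v)\|_*$. By the Cauchy--Schwarz inequality,
\[
\|X(v)\|_*^2\le\tr(O'\Psi_TO)\tr(X(v)'\Psi_T^{-1}X(v)).
\]
On $\mathcal D$, $\tr(O'\Psi_TO)\le\bar nn+\sum_k\|X_k\|_F^2\le2\kappa n\bar n$ and $\|X(v)\|_*^2\ge n^2\bar n\|v\|^2/\kappa^2$. The claim follows.
\end{proof}

\subsection{Proof of Lemma \ref{filter}}

For $\tau>0$ put $\Phi_\tau(D)=\log\det(I+D'D/\tau^2)$. Let $D_\tau$ be the part of the singular value decomposition of $D$ with singular values above $\tau$. The next lemma uses the log-determinant argument of Lai and Wei (1982), once forwards and once backwards in time.

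\begin{lemma}\label{trace}
For every $T\times T$ matrix $D$ and every $\tau>0$, $|\tr D_\tau|\le(\|D\|_H+2\tau)\Phi_\tau(D)$.
\end{lemma}

\begin{proof}
We may assume $D_\tau\ne0$. Write $D_\tau=U\Sigma V'$, where $U$ and $V$ have orthonormal columns and $\Sigma\succeq\tau I$ is diagonal. Let $g_t'$ and $h_t'$ be the rows of $U$ and $V\Sigma$, so that $\tr D_\tau=\sum_tg_t'h_t$. Define
\[
G_t=\tau^2\Sigma^{-2}+\sum_{s\le t}g_sg_s',\qquad H_t=\tau^2I+\sum_{s\ge t}h_sh_s'.
\]
Let $U_{\le t}$ and $V_{\ge t}$ consist of the indicated rows. Then $G_t=A_1'A_1$ and $H_t=A_2'A_2$, where
\[
A_1=\begin{pmatrix}\tau\Sigma^{-1}\\U_{\le t}\end{pmatrix},\quad
A_2=\begin{pmatrix}\tau I\\V_{\ge t}\Sigma\end{pmatrix},\quad
A_1A_2'=\begin{pmatrix}\tau^2\Sigma^{-1}&\tau V_{\ge t}'\\\tau U_{\le t}&(D_\tau)_{\le t,\ge t}\end{pmatrix}.
\]
Since $\|D-D_\tau\|\le\tau$, both diagonal blocks have norm at most $\|D\|_H+\tau$. Both off-diagonal blocks have norm at most $\tau$. Hence $\|G_t^{1/2}H_t^{1/2}\|=\|A_1A_2'\|\le\|D\|_H+2\tau$, and
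\[
|\tr D_\tau|\le(\|D\|_H+2\tau)\Big(\sum_tg_t'G_t^{-1}g_t\Big)^{1/2}\Big(\sum_th_t'H_t^{-1}h_t\Big)^{1/2}.
\]
Now $g_t'G_t^{-1}g_t=1-\det G_{t-1}/\det G_t\le\log(\det G_t/\det G_{t-1})$. So the first sum is at most $\log\det(I+\Sigma^2/\tau^2)\le\Phi_\tau(D)$. In the same way, the second is at most $\log(\det H_1/\det H_{T+1})=\log\det(I+\Sigma^2/\tau^2)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{filter}]
For lower triangular $Q$, the matrix $BQ$ is strictly lower triangular. It affects neither $\|MQ\|_H$ nor $\tr(MQ)$, so we may take $B=0$. We may also assume $\tau>0$. Put $A=L+V$.

We first bound the value of the program. We have $A'A\preceq2L'L+2V'V$, and $\log\det(I+P_1+P_2)\le\log\det(I+P_1)+\tr P_2$ for $P_1,P_2\succeq0$. Together with the concavity of the logarithm, this yields
\[
\Phi_\tau(A)\le r\log\Big(1+\frac{2\|L\|_F^2}{r\tau^2}\Big)+\frac{2\|V\|_F^2}{\tau^2}\le r\log\Big(1+\frac{e^{q/r}}2\Big)+\frac q2\le2q.
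\]
Let $Q_0$ be the lower triangular Cholesky factor in $Q_0Q_0'=(I+A'A/\tau^2)^{-1}$. Then $\|Q_0\|\le1$, $\|AQ_0\|\le\tau$ and
\[
\tr(I-Q_0)\le-\sum_t\log(Q_0)_{tt}=\Phi_\tau(A)/2\le q.
\]
So $Q_0$ is feasible, and $\|M\hat Q\|_H\le\|MQ_0\|_H\le\tau+\|E\|\le2\tau$.

Next we bound $\tr(L\hat Q)$. Let $D=A\hat Q$. Then $\|D\|_H\le3\tau$, and $\Phi_\tau(D)\le\Phi_\tau(A)\le2q$ because $\|\hat Q\|\le1$. Lemma \ref{trace} gives $|\tr D_\tau|\le10q\tau$. Moreover $\rank(D_\tau)\le2q/\log2\le3q$. Hence
\[
L\hat Q-D_\tau=(D-D_\tau)-V\hat Q
\]
has rank at most $4q$. With $P$ the projection on its column space,
\[
|\tr(L\hat Q-D_\tau)|\le|\tr(P(D-D_\tau))|+|\tr(PV\hat Q)|\le4q\tau+2\sqrt q\|V\|_F\le5q\tau.
\]
Thus $|\tr(L\hat Q)|\le15q\tau$.

Finally, let $F=(2I-\hat Q-\hat Q')-\diag(I-\hat Q)$, where $\diag$ keeps the diagonal part. The matrix $F-(I-\hat Q)$ is strictly upper triangular and $E+V$ is upper triangular. Therefore $\tr((E+V)(I-\hat Q))=\tr((E+V)F)$. Since $\|\hat Q\|\le1$, $F$ is the difference of two positive semidefinite matrices with traces at most $2q$ and $q$. So $\|F\|_*\le3q$. Also $\|F\|_F^2\le2\|I-\hat Q\|_F^2\le4\tr(I-\hat Q)\le4q$. It follows that
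\[
|\tr((E+V)(I-\hat Q))|\le3q\|E\|+2\sqrt q\|V\|_F\le3q\tau.
\]
Since $\tr(M\hat Q)-\tr(E+V)=\tr(L\hat Q)-\tr((E+V)(I-\hat Q))$, the proof is complete.
\end{proof}

\subsection{Proofs of Theorems \ref{upper} and \ref{ci}}

\begin{lemma}\label{noise}
Let Assumption \ref{a1} hold and fix $k$.
\begin{enumerate}[(a)]
\item The $\psi_2$-norms of $\langle Z_k,\eps\rangle$, $\|\eps\|$ and $\|\eps Z_k'\|$ are at most $C\sigma\sqrt n$, $C\sigma\sqrt{\bar n}$ and $C\sigma\sqrt N$, respectively.
\item Let $1\le\theta\le T$. The upper triangular part $U$ of $WZ_k'\eps W^{-1}$, including the diagonal, can be written as $E_k+V_k$. Here $\|E_k\|\le C\sigma\sqrt{T/\theta}$, and $\|V_k\|_F$ has $\psi_2$-norm at most $C\sigma\sqrt T$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The vector $z_{k,t}$ is $\mathcal F_{t-1}$-measurable, and $\sum_t\|z_{k,t}\|^2\le n$ by Lemma \ref{instr}. For unit vectors $u,v$ of the appropriate dimensions,
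\[
u'\eps v=\sum_t(v_tu)'\eps_t,\qquad u'\eps Z_k'v=\sum_t(z_{k,t}'v)\,u'\eps_t.
\]
In both sums the squared norms of the weights add up to at most one. Proposition \ref{conc} gives the three claims.

(b) Let $\ell=\lceil T/\theta\rceil\le2T/\theta$. Split $\{1,\dots,T\}$ into $p\le2\theta$ consecutive blocks $\mathcal T_1,\dots,\mathcal T_p$ of length $\ell$, the last possibly shorter. For $i\le j$, let $U^{ij}$ be the corresponding block of $U$. For unit vectors $u$ and $v$,
\[
u'U^{ij}v=\sum_{t\in\mathcal T_j}a_t'\eps_t,\qquad a_t=v_t\sum_{s\in\mathcal T_i,\ s\le t}u_se^{-\theta(t-s)/T}z_{k,s}.
\]
The $a_t$ are predictable. Since $\|Z_k\|\le1$ and $t-s\ge(j-i-1)\ell$, we have $\|a_t\|\le|v_t|e^{1-(j-i)}$. Put $w_{ij}=\sigma e^{1-(j-i)}$. By Proposition \ref{conc}, the excess $\chi_{ij}=(\|U^{ij}\|-5w_{ij}\sqrt{2\ell})_+$ has $\psi_2$-norm at most $Cw_{ij}$.

Form $E_k$ by capping the singular values of each $U^{ij}$ at $5w_{ij}\sqrt{2\ell}$, and let $V_k=U-E_k$. Summing over the block diagonals gives $\|E_k\|\le5\sigma\sqrt{2\ell}\sum_{j\ge0}e^{1-j}$. Furthermore, $\|V_k\|_F^2\le\ell\sum_{i\le j}\chi_{ij}^2$. By the triangle inequality, this has $\psi_1$-norm at most $C\ell p\sigma^2\le C\sigma^2T$.
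\end{proof}

\begin{proof}[Proof of Theorem \ref{upper}]
Since $n\ge R/c_0$, we have $1\le\theta\le T$ and $q\le8c_0n$. We claim that, simultaneously for all $b$ and with $d=\beta-b$,
\begin{equation}\label{rem}
|\Delta_k(b)|\le100\sqrt q\,\|X(d)\|_F+\zeta_k,
\end{equation}
where $\zeta_k$ does not depend on $b$ and has $\psi_2$-norm at most $C\sigma n\sqrt{\bar n}\,a_{N,T}$.

Let $N\le T$, so that $\theta=1$. Apply Lemma \ref{oracle}(b) to $G=\Gamma Z_k'+\eps Z_k'+X(d)Z_k'$. Then $\Delta_k(b)=\tr D$, and
\[
|\tr D|\le\sqrt{2R}\|D\|_F\le4R\|\eps Z_k'\|+\sqrt q\|X(d)\|_F.
\]
By Lemma \ref{noise}(a), the first term has $\psi_2$-norm at most $C\sigma R\sqrt N=C\sigma n\sqrt{\bar n}\,R/\sqrt{NT}$. This proves (\ref{rem}).

Let $N>T$. By (\ref{resid}), $M$ has the form required in Lemma \ref{filter}, with
\[
L=WZ_k'DW^{-1},\qquad r=2R,\qquad E=E_k,\qquad V=V_k+V_d.
\]
Here $V_d$ is the upper triangular part of $WZ_k'X(d)W^{-1}$. The conjugation does not increase entries on or above the diagonal, so $\|V_d\|_F\le\|X(d)\|_F$. It leaves the diagonal unchanged, so $\tr(E+V)=\langle Z_k,\eps\rangle+(Jd)_k$. Hence $|\Delta_k(b)|\le20q\tau$. We have $\|L\|_F\le e^\theta\|D\|_F$ and $q/(2r)=2\theta$. Inserting (\ref{resid}) gives
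\[
q\tau\le q\|E_k\|+2\sqrt q\|V_k\|_F+4qe^{-\theta}\|\eps\|+(2+8\sqrt\theta e^{-\theta})\sqrt q\|X(d)\|_F.
\]
The last bracket is at most 5. Let $\zeta_k$ be 20 times the sum of the first three terms. By Lemma \ref{noise}, its $\psi_2$-norm is at most
\[
C\sigma\big(R\sqrt{\theta T}+R\theta e^{-\theta}\sqrt N\big)=C\sigma T\sqrt N\Big(R\sqrt{\frac\theta{NT}}+\frac{R\theta}Te^{-\theta}\Big).
\]
If $\theta=m$, then $N=Te^{m-1}$ shows that the second term in the bracket is at most the first. Otherwise $\theta=c_0T/R$, and the second term is at most $e^{-c_0T/R}$. In both cases the bracket is at most $2a_{N,T}$, which proves (\ref{rem}).

Now work on $\mathcal D$. By (\ref{step}), (\ref{rem}) and Lemma \ref{instr},
\[
\|b^{(j+1)}-\beta\|\le200\sqrt{\frac{K\kappa^7q}n}\,\|b^{(j)}-\beta\|+\zeta,\qquad\zeta=\frac{2\kappa^3}{n\sqrt{\bar n}}\sum_k\big(|\langle Z_k,\eps\rangle|+\zeta_k\big).
\]
By (\ref{tuning}), the coefficient of $\|b^{(j)}-\beta\|$ is at most $1/2$. Iterating and using Lemma \ref{oracle}(a),
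\[
\|\tilde\beta-\beta\|\le2\zeta+\frac{4\kappa\|\eps\|}{NT\sqrt{\bar n}}.
\]
By Lemma \ref{noise}(a) and the bound on $\zeta_k$, the right-hand side has $\psi_2$-norm at most $C_1\sigma a_{N,T}$. Markov's inequality completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ci}]
Take $x=\sqrt{\log(4/\alpha)}$ in Theorem \ref{upper}. The probability that $\mathcal D$ occurs and some $I_k$ misses $\beta_k$ is then at most $\alpha/2$. This gives the second claim. Adding $\Prob(\mathcal D^c)\le\alpha/2$ gives the first.
\end{proof}

\subsection{Proof of Theorem \ref{lower}}

All the lower bounds use one construction. In each period a signal is sent about the part of the loading that has not yet been learned, as in the feedback code of Schalkwijk and Kailath (1966).

Let $\xi_1,\dots,\xi_T$ be vectors of independent uniform signs. Let $\lambda_i\sim N(0,I_R)$ and $e_{i,t},u_{i,t}\sim N(0,1)$, with all these variables independent. Let $k_t,f_t\in\mathbb R^R$ be functions of $\xi_1,\dots,\xi_t$. Start from $P_0=I_R$ and $h_{i,0}=0$. Provided that
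\begin{equation}\label{admiss}
k_t'P_{t-1}^{-1}k_t<1,
\end{equation}
define $\bar P_t=P_{t-1}-k_tk_t'$, $\omega_t^2=1+f_t'\bar P_tf_t$, $g_t=\bar P_tf_t/\omega_t$, $P_t=\bar P_t-g_tg_t'$, and
\begin{align*}
v_{i,t}&=k_t'P_{t-1}^{-1}(\lambda_i-h_{i,t-1})+(1-k_t'P_{t-1}^{-1}k_t)^{1/2}u_{i,t},\\
\nu_{i,t}&=\big(f_t'(\lambda_i-h_{i,t-1}-k_tv_{i,t})+e_{i,t}\big)/\omega_t,\\
h_{i,t}&=h_{i,t-1}+k_tv_{i,t}+g_t\nu_{i,t}.
\end{align*}
The definition of $\nu_{i,t}$ gives two representations of the same variable:
\begin{equation}\label{two}
w_{i,t}:=\lambda_i'f_t+e_{i,t}=f_t'k_t\,v_{i,t}+f_t'h_{i,t-1}+\omega_t\nu_{i,t}.
\end{equation}

\begin{lemma}\label{kalman}
Suppose that (\ref{admiss}) holds up to period $t$. Then the $v_{i,s}$ and $\nu_{i,s}$, $s\le t$, are i.i.d.\ $N(0,1)$ and independent of the signs. Given the signs, the $h_{i,t}$ are i.i.d.\ $N(0,I-P_t)$ across $i$. Moreover $0\prec P_t\preceq I$, $\|g_t\|\le\|f_t\|$ and
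\[
\tr(I-P_t)\le\sum_{s\le t}(\|k_s\|^2+\|f_s\|^2).
\]
\end{lemma}

\begin{proof}
Condition on the signs. All variables are then centered and jointly gaussian, and they are independent across $i$. Suppose that $\lambda_i-h_{i,t-1}$ has variance $P_{t-1}\succ0$ and is independent of the earlier $v_{i,s}$ and $\nu_{i,s}$. This holds for $t=1$.

Then $v_{i,t}$ is independent of those earlier variables. It has variance one and covariance $k_t$ with $\lambda_i-h_{i,t-1}$. So $\lambda_i-h_{i,t-1}-k_tv_{i,t}$ is also independent of $v_{i,t}$. Its variance is $\bar P_t$, which is positive definite by (\ref{admiss}). Likewise $\nu_{i,t}$ is independent of $v_{i,t}$ and the earlier variables. It has variance one and covariance $g_t$ with this residual. Hence $\lambda_i-h_{i,t}$ is independent of all $v_{i,s}$ and $\nu_{i,s}$ with $s\le t$, and has variance $P_t=(\bar P_t^{-1}+f_tf_t')^{-1}\succ0$.

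This completes the induction. The conditional law of the $v_{i,s}$ and $\nu_{i,s}$ does not depend on the signs, which gives the independence. The remaining claims follow from $I-P_t=\sum_{s\le t}(k_sk_s'+g_sg_s')$, $\bar P_t\preceq I$ and $\omega_t\ge1$.
\end{proof}

We use two filtrations. For the first representation in (\ref{two}), $\mathcal F_t$ is generated by all the signs, all $\lambda_i$ and $u_{i,s}$, and the $e_{i,s}$ with $s\le t$. For the second, $\mathcal G_t$ is generated by all $v_{i,s}$, and by the $\xi_s$ and $\nu_{i,s}$ with $s\le t$. In both, $v_{i,t}$ and $h_{i,t-1}$ are known at time $t-1$.

\begin{proof}[Proof of Theorem \ref{lower}]
Suppose that $I$ has coverage $1-\alpha$ in two models whose laws of the data are within $\alpha$ in total variation. Then, in either model, $I$ contains both slopes with probability at least $1-3\alpha$. It suffices to construct such pairs. Multiplying $Y$ by a constant rescales $\beta$ and $\sigma$ alike. We may thus take $\sigma^2=3$ in (a) and $\sigma^2=1$ in (b).

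Assume first that $N\ge T$. In each model below, the rows of $X_1$ are i.i.d.\ centered gaussian vectors whose covariance matrix has eigenvalues in $[3/4,4/3]$. By Chebyshev's inequality and Proposition \ref{facts}(a), with probability at least $1-C/N$ we have $NT/2\le\|X_1\|_F^2\le2NT$ and $\|X_1\|\le3.5\sqrt N$. Then $\|X_1\|_*\ge\|X_1\|_F^2/\|X_1\|\ge T\sqrt N/7$, so $\mathcal D$ holds. Choose $N_0$ such that $C/N\le\alpha/2$ and $Ne^{-N/2}\le\alpha$ for all $N\ge N_0$.

\medskip
\noindent\textit{The first term in (a).} Put $R_0=\lceil R/2\rceil$, $\rho=e^{-m/(8T)}$ and $\delta=\frac1{30}\sqrt{m/(NT)}$. Since $N=Te^{m-1}$,
\begin{equation}\label{num}
\sum_{j\ge1}\rho^{2j}\le\frac{4T}m,\qquad\delta\rho^{-2T}=\frac{\sqrt{em}\,e^{-m/4}}{30T}\le\frac1{20T}.
\end{equation}
Let $\xi_t$ have $R_0$ coordinates. Let the columns of $O_t$ be orthonormal eigenvectors for the $R_0$ smallest eigenvalues of $I-P_{t-1}$, and let $\mu_t$ be the largest of these eigenvalues. Set
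\[
k_t=\sqrt\delta\,\rho^{-t}O_t\xi_t,\qquad f_t=\sqrt\delta\,\rho^tO_t\xi_t.
\]
Then $f_t'k_t=R_0\delta$ and $\|f_t\|^2\le\|k_t\|^2=R_0\delta\rho^{-2t}\le1/20$.

We check (\ref{admiss}) by induction. At least $R-R_0+1\ge R_0$ eigenvalues of $I-P_{t-1}$ are no smaller than $\mu_t$. So Lemma \ref{kalman} and (\ref{num}) give
\[
\mu_t\le\frac{\tr(I-P_{t-1})}{R_0}\le2\delta\sum_{s<t}\rho^{-2s}\le\frac{8T\delta\rho^{-2t}}m\le\frac25.
\]
Hence $k_t'P_{t-1}^{-1}k_t\le\|k_t\|^2/(1-\mu_t)<1$.

The first model has $x_{i,t}=v_{i,t}$ and $y_{i,t}=w_{i,t}$. Its slope is zero, its effects are $\lambda_i'f_t$ and its errors are the $e_{i,t}$. It satisfies Assumption \ref{a1} with $(\mathcal F_t)$.

Let $A_t$ be the $N\times R_0$ matrix with rows $\sqrt\delta\rho^th_{i,t-1}'O_t$. It is $\mathcal G_{t-1}$-measurable. The second model has the same regressor, slope $R_0\delta$, $\Gamma=0$ and errors
\[
\eps_t=A_t\xi_t1\{\|A_t\|\le1\}+\omega_t(\nu_{1,t},\dots,\nu_{N,t})'.
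\]
Given $\mathcal G_{t-1}$ and $\xi_t$, the second summand is $N(0,\omega_t^2I)$ with $\omega_t^2\le2$. Averaging next over the signs $\xi_t$, which are independent of $\mathcal G_{t-1}$, gives $\E[e^{a'\eps_t}\mid\mathcal G_{t-1}]\le e^{3\|a\|^2/2}$. So Assumption \ref{a1} holds with $(\mathcal G_t)$.

By (\ref{two}), the two data sets coincide unless $\|A_t\|>1$ for some $t$. Given the signs, the rows of $A_t$ are i.i.d.\ centered gaussian with a covariance matrix of norm $\delta\rho^{2t}\mu_t\le8T\delta^2/m$. By Proposition \ref{facts}(a), $\|A_t\|^2\le72NT\delta^2/m<1$ with probability at least $1-e^{-N/2}$. The total variation distance is therefore at most $Te^{-N/2}\le\alpha$. The slopes differ by $R_0\delta\ge\sigma R\sqrt{m/(NT)}/120$.

\medskip
\noindent\textit{The second term in (a).} Put $T_0=\lceil T/R\rceil$, $\rho=1/10$ and $\delta=\rho^{2T_0}/4$. Run the construction for $T_0$ periods with one factor, no signs, $k_t=\sqrt\delta\rho^{-t}$ and $f_t=\sqrt\delta\rho^t$. Condition (\ref{admiss}) holds because $1-P_{t-1}+k_t^2\le2\sum_{s\le T_0}k_s^2<1$. Take $y_{i,t}=w_{i,t}$ and
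\[
x_{i,t}=v_{i,t}+\frac{f_th_{i,t-1}}\delta=v_{i,t}+\sum_{s<t}\rho^{t-s}v_{i,s}+\sum_{s<t}\frac{f_tg_s}\delta\nu_{i,s}.
\]
Since $|f_tg_s|/\delta\le\rho^{s+t}$, the two sums form a linear map of a standard gaussian vector with norm at most $\rho/(1-\rho)+\rho^2/(1-\rho^2)<1/8$. The covariance matrix of $(x_{i,t})_{t\le T_0}$ therefore has eigenvalues in $[3/4,4/3]$. By (\ref{two}),
\[
y_{i,t}=\lambda_if_t+e_{i,t}=\delta x_{i,t}+\omega_t\nu_{i,t}.
\]
The regressor is predetermined in both filtrations, and $\omega_t^2\le2$. So both representations satisfy Assumption \ref{a1}.

Place $R$ independent copies of this panel one after the other in time and keep the first $T$ periods. We obtain two models with identical data. One has slope zero and $\rank(\Gamma)\le R$. The other has $\Gamma=0$ and slope $\delta\ge e^{-10T/R}/4$. This proves (a) for $N\ge T$.

\medskip
\noindent\textit{The case $N<T$ in (a).} Here $m=1$ and $e^{-10T/R}\le R/T\le R/\sqrt{NT}$, so only the first term matters. Take the first pair of models for an $N\times N$ panel and multiply the regressor by $\sqrt{T/N}$. Append $T-N$ periods with zero regressor, zero effects and independent standard gaussian errors. With probability at least $1-\alpha/2$, we then have $\|X_1\|_F^2\le2NT$ and $\|X_1\|_*\ge N\sqrt T/7$. The slopes now differ by $R_0/(30\sqrt{NT})$, as required.

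\medskip
\noindent\textit{Part (b).} Use the first construction with one factor and $\rho=e^{-m/(8T)}$, but with $\delta=c\,m^{1/4}/\sqrt{NT}$, where $c\le1/132$ is chosen below. Condition (\ref{admiss}) still holds because $\delta$ has been decreased. Let $\Prob_1$ be the law of the data $x_{i,t}=v_{i,t}$, $y_{i,t}=w_{i,t}-\delta v_{i,t}$. This model has slope $-\delta$, one factor, and i.i.d.\ $N(0,1)$ errors independent of $\Gamma$. Under $\Prob_0$, let all $x_{i,t}$ and $y_{i,t}$ be independent $N(0,1)$, so that $\beta=0$ and $\Gamma=0$.

Under $\Prob_1$ and given the signs, the $N$ vectors $(x_{i,1},\dots,x_{i,T},y_{i,1},\dots,y_{i,T})$ are i.i.d.\ centered gaussian. By (\ref{two}), $\cov(v_{i,s},w_{i,t})=k_sf_t1\{s\le t\}$ and $\cov(w_{i,s},w_{i,t})=f_sf_t+1\{s=t\}$. Thus $\cov(x_{i,s},x_{i,t})=1\{s=t\}$ and
\begin{align*}
\cov(x_{i,s},y_{i,t})&=\delta\rho^{t-s}\xi_s\xi_t1\{s<t\},\\
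\cov(y_{i,s},y_{i,t})&=1\{s=t\}+(\delta\rho^{s+t}-\delta^2\rho^{|s-t|})\xi_s\xi_t.
\end{align*}
The covariance matrix is therefore $I+\Xi\Omega\Xi$, where $\Xi=\diag(\xi_1,\dots,\xi_T,\xi_1,\dots,\xi_T)$ and $\Omega$ is deterministic. An entry of $\Omega$ with dates $s$ and $t$ is at most $\delta\rho^{|s-t|}$ in absolute value.

Let $\ell=\sum_{j\ge1}\rho^{j/2}\le16T/m$ and $\eta=2\delta(1+2\ell)$. Then
\begin{equation}\label{eta}
\eta\le66c\,m^{1/4}e^{-(m-1)/2}\le1/2.
\end{equation}
Bounding row sums gives $\|\Omega\|\le\eta$. An entry of $\Omega^2$ with dates $s$ and $t$ is in absolute value at most $2\delta^2\sum_u\rho^{|s-u|+|u-t|}\le\eta\delta\rho^{|s-t|/2}$.

The product of two independent copies of $\Xi$ has the law of $\Xi$. So Proposition \ref{facts}(c) gives
\[
\int\Big(\frac{d\Prob_1}{d\Prob_0}\Big)^2d\Prob_0=\E\det(I-A)^{-N/2},\qquad A=\Omega\Xi\Omega\Xi.
\]
As $\|A\|\le1/4$, we have $-\log\det(I-A)=\sum_{j\ge1}\tr(A^j)/j\le\tr A+\|A\|_F^2$. Furthermore,
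\[
\frac N2\big(\tr A+\|A\|_F^2\big)=\frac N2\sum_{a,b=1}^{2T}\big(\Omega_{ab}^2+(\Omega^2)_{ab}^2\big)\Xi_{aa}\Xi_{bb}=:\sum_{s,t=1}^T\pi_{st}\xi_s\xi_t,
\]
where $\pi_{st}$ collects the four pairs $(a,b)$ with dates $s$ and $t$. The bounds on the entries give $0\le\pi_{st}\le4N\delta^2\rho^{|s-t|}$, and hence
\[
\sum_{s\ne t}\pi_{st}^2\le32N^2\delta^4T\ell\le512c^4.
\]
The only entry of $\Omega$ with both dates equal to $t$ that can be non-zero is $\delta\rho^{2t}-\delta^2$. Using (\ref{eta}), $\delta\le\eta$ and $me^{1-m}\le1$,
\[
\sum_t\pi_{tt}\le\frac N2\big(\delta^2\ell+T\delta^4+4T\eta^2\delta^2\big)\le8c^2+3\cdot66^2c^4.
\]
By Proposition \ref{facts}(b), the second moment of the likelihood ratio is at most $e^{Cc^2}$ for small $c$, with $C$ absolute. The total variation distance is then at most $(e^{Cc^2}-1)^{1/2}$. This is below $\alpha$ for a suitable $c$ depending only on $\alpha$.
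\end{proof}

\section{Appendix B}

\begin{proposition}\label{conc}
\leavevmode
\begin{enumerate}[(a)]
\item Let Assumption \ref{a1} hold. If $a_t\in\mathbb R^N$ is $\mathcal F_{t-1}$-measurable and $\sum_t\|a_t\|^2\le A^2$ almost surely, then $\E\exp(s\sum_ta_t'\eps_t)\le\exp(s^2\sigma^2A^2/2)$ for all $s\in\mathbb R$.
\item Let $G$ be a random $n_1\times n_2$ matrix such that $\E\exp(su'Gv)\le\exp(s^2w^2/2)$ for all $s\in\mathbb R$ and all unit vectors $u,v$. Then, for $x\ge0$,
\[
\Prob\big(\|G\|>w(5\sqrt{n_1+n_2}+2x)\big)\le e^{-x^2/2}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
For (a), the process $\exp(\sum_{j\le t}(sa_j'\eps_j-s^2\sigma^2\|a_j\|^2/2))$ is a supermartingale started at one. For (b), the unit spheres have $1/4$-nets with at most $9^{n_1}$ and $9^{n_2}$ points, and $\|G\|$ is at most twice the maximum of $u'Gv$ over these nets (Vershynin, 2018, Section 4.4). A Chernoff bound and a union bound show that the probability is at most $9^{n_1+n_2}\exp(-(2.5\sqrt{n_1+n_2}+x)^2/2)\le e^{-x^2/2}$.
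\end{proof}

\begin{proposition}\label{facts}
\leavevmode
\begin{enumerate}[(a)]
\item If $G$ is $N\times p$ with i.i.d.\ $N(0,1)$ entries and $p\le N$, then $\Prob(\|G\|>3\sqrt N)\le e^{-N/2}$.
\item There is an absolute constant $C$ such that, for independent uniform signs $\xi_t$ and real $\pi_{st}$ with $\sum_{s\ne t}\pi_{st}^2\le1/C$,
\[
\E\exp\Big(\sum_{s\ne t}\pi_{st}\xi_s\xi_t\Big)\le\exp\Big(C\sum_{s\ne t}\pi_{st}^2\Big).
\]
\item Let $p_0$, $p_1$ and $p_2$ be the densities of $N(0,I)$, $N(0,I+\Omega_1)$ and $N(0,I+\Omega_2)$, where $\|\Omega_1\|,\|\Omega_2\|\le1/2$. Then $\int p_1p_2/p_0=\det(I-\Omega_1\Omega_2)^{-1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Part (a) follows from Theorem II.13 of Davidson and Szarek (2001). Part (b) is the moment generating function bound in the proof of the Hanson--Wright inequality in Vershynin (2018, Section 6.2). For (c), put $\Sigma_j=I+\Omega_j$. The matrix $\Sigma_1^{-1}+\Sigma_2^{-1}-I$ is positive definite, so the gaussian integral equals
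\[
\det\big(\Sigma_1(\Sigma_1^{-1}+\Sigma_2^{-1}-I)\Sigma_2\big)^{-1/2}=\det(I-\Omega_1\Omega_2)^{-1/2}.\qedhere
\]
\end{proof}

\section*{References}
\begin{list}{}{\setlength{\leftmargin}{1.5em}\setlength{\itemindent}{-1.5em}\setlength{\itemsep}{0pt}}
\small
\item Arellano, M. and O. Bover (1995). Another look at the instrumental variable estimation of error-components models. \textit{Journal of Econometrics} 68, 29--51.
\item Armstrong, T. B., M. Weidner and A. Zeleneev (2023). Robust estimation and inference in panels with interactive fixed effects. arXiv:2210.06639, version of July 2023.
\item Arveson, W. (1975). Interpolation problems in nest algebras. \textit{Journal of Functional Analysis} 20, 208--233.
\item Azoury, K. S. and M. K. Warmuth (2001). Relative loss bounds for on-line density estimation with the exponential family of distributions. \textit{Machine Learning} 43, 211--246.
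\item Bai, J. (2009). Panel data models with interactive fixed effects. \textit{Econometrica} 77, 1229--1279.
\item Chamberlain, G. (2022). Feedback in panel data models. \textit{Journal of Econometrics} 226, 4--20.
\item Chetverikov, D. and E. Manresa (2022). Spectral and post-spectral estimators for grouped panel data models. Working paper.
\item Davidson, K. R. and S. J. Szarek (2001). Local operator theory, random matrices and Banach spaces. In \textit{Handbook of the Geometry of Banach Spaces}, Vol.~1. North-Holland.
\item Deshpande, Y., A. Javanmard and M. Mehrabi (2023). Online debiasing for adaptively collected high-dimensional data with applications to time series analysis. \textit{Journal of the American Statistical Association} 118, 1126--1139.
\item Deshpande, Y., L. Mackey, V. Syrgkanis and M. Taddy (2018). Accurate inference for adaptive linear models. \textit{International Conference on Machine Learning}.
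\item Higgins, A. (2021). Fixed $T$ estimation of linear panel data models with interactive fixed effects. arXiv:2110.05579.
\item Holtz-Eakin, D., W. Newey and H. S. Rosen (1988). Estimating vector autoregressions with panel data. \textit{Econometrica} 56, 1371--1395.
\item Javanmard, A. and A. Montanari (2014). Confidence intervals and hypothesis testing for high-dimensional regression. \textit{Journal of Machine Learning Research} 15, 2869--2909.
\item Kock, A. B. and H. Tang (2015). Uniform inference in high-dimensional dynamic panel data models. arXiv preprint.
\item Lai, T. L. and C. Z. Wei (1982). Least squares estimates in stochastic regression models with applications to identification and control of dynamic systems. \textit{Annals of Statistics} 10, 154--166.
\item Moon, H. R. and M. Weidner (2015). Linear regression for panel with unknown number of factors as interactive fixed effects. \textit{Econometrica} 83, 1543--1579.
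\item Moon, H. R. and M. Weidner (2017). Dynamic linear panel regression models with interactive fixed effects. \textit{Econometric Theory} 33, 158--195.
\item Moon, H. R. and M. Weidner (2018). Nuclear norm regularized estimation of panel regression models. arXiv:1810.10987.
\item Pesaran, M. H. (2006). Estimation and inference in large heterogeneous panels with a multifactor error structure. \textit{Econometrica} 74, 967--1012.
\item Schalkwijk, J. P. M. and T. Kailath (1966). A coding scheme for additive noise channels with feedback, I. \textit{IEEE Transactions on Information Theory} 12, 172--182.
\item van de Geer, S., P. B\"uhlmann, Y. Ritov and R. Dezeure (2014). On asymptotically optimal confidence regions and tests for high-dimensional models. \textit{Annals of Statistics} 42, 1166--1202.
\item Vershynin, R. (2018). \textit{High-Dimensional Probability}. Cambridge University Press.
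\item Vovk, V. (2001). Competitive on-line statistics. \textit{International Statistical Review} 69, 213--248.
\item Zhang, C.-H. and S. S. Zhang (2014). Confidence intervals for low dimensional parameters in high dimensional linear models. \textit{Journal of the Royal Statistical Society, Series B} 76, 217--242.
\item Zhu, Y. (2019). How well can we learn large factor models without assuming strong factors? arXiv:1910.10382.
\end{list}

\end{document}
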